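\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thmA}{Theorem}
\newtheorem{corA}[thmA]{Corollary}
\renewcommand{\thethmA}{\Alph{thmA}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\D}{\operatorname{DSG}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hc}{H_{\rm ch}}

\title{\bf Weak relative Dixmier property and crossed products by locally compact groups}
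\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A\subset M$ be an inclusion of von Neumann algebras with a faithful normal semifinite operator valued weight $E$. Isono showed that a positive element $x$ with $E(x)<\infty$ can be averaged into $A'\cap M$ by unitaries of $A$. We show that it suffices for $x$ to be integrable modulo a locally compact group of unitaries normalizing $A$. In particular, $A\subset N\rtimes G$ has the weak relative Dixmier property for every action of a locally compact group $G$ on $N$ and every invariant subalgebra $A\subset N$ with expectation. The case of the modular action is the relative bicentralizer theorem. As applications, we prove the conjecture of Boutonnet and Brothier on intermediate subfactors for strictly outer actions on $\sigma$-finite factors, and the bicentralizer conjecture of Houdayer and Marrakchi for strictly outer actions of amenable groups.
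\end{abstract}

\section{Introduction}

Given an inclusion $A\subset M$ of von Neumann algebras and $x\in M$, write $\cK(x,A)$ for the $\sigma$-weakly closed convex hull of $\{vxv^*\mid v\in\mathcal U(A)\}$. The inclusion has the \emph{weak relative Dixmier property} \cite{Po99} if $\cK(x,A)$ meets $A'\cap M$ for all $x\in M$. This is automatic when $A$ is amenable, and it fails for $A\subset\B(\cH)$ otherwise. The problem is therefore to decide which inclusions, or which elements, can be averaged.

Marrakchi \cite{Ma19} established the property for inclusions with a faithful normal conditional expectation. Isono \cite[Theorem A]{Is25} allowed an operator valued weight $E$ and obtained the conclusion for positive elements with $E(x)<\infty$. Zhou \cite{Zh26} gave a second proof, with a variant for weights taking values in a Poisson boundary.

Elements with $E(x)=\infty$ are much harder to treat. For a type $\rm III_1$ factor inside its continuous core, averaging them is equivalent to Connes' bicentralizer problem \cite{Ha85}, which was recently solved by Houdayer and Marrakchi \cite{HM26}. The relative bicentralizer conjecture amounts to the property for $A\subset N\rtimes_\sigma\R$, where $A\subset N$ is with expectation and $\sigma$ is the modular action \cite{Ma23}. It was proved in \cite{OA26} and \cite{Zh26}. These solutions depend on the group being $\R$. For instance, Zhou's proof rests on the recurrence of symmetric random walks, which fails in dimension three.

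Our main result allows an arbitrary locally compact group. Let $C_c(G,A)$ be the space of compactly supported $\sigma$-strong$^*$ continuous functions $G\to A$. For a unitary representation $u$ of $G$ in $M$, put $u(\xi)=\int_Gu_g\xi(g)\,dg$.

\begin{thmA}\label{A}
Let $A\subset M$ be an inclusion of von Neumann algebras with a faithful normal semifinite operator valued weight $E\colon M\to A$. Let $u\colon G\to\mathcal U(M)$ be a strongly continuous representation of a locally compact group such that $u_gAu_g^*=A$ for all $g$. Suppose that $x\in M^+$ satisfies, for some constant $C$,
\begin{equation}\label{int}
E\big(u(\xi)^*x\,u(\xi)\big)\le C\int_G\xi(g)^*\xi(g)\,dg\qquad\text{for all }\xi\in C_c(G,A).
\end{equation}
Then $\cK(x,A)$ intersects $A'\cap M$. Moreover, a single point $\sigma$-weak limit of convex combinations of maps $\Ad(v)$, $v\in\mathcal U(A)$, sends all such $x$ into $A'\cap M$.
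\end{thmA}

For the trivial group, \eqref{int} says that $E(x)<\infty$, and we recover Isono's theorem. In a crossed product, \eqref{int} holds for every positive element, although $E(1)=\infty$ unless $G$ is discrete.

\begin{corA}\label{B}
Let $G$ be a locally compact group.
\begin{enumerate}
\item Let $G$ act continuously on $N$, and let $A\subset N$ be a globally invariant subalgebra with a faithful normal conditional expectation, not necessarily equivariant. Then $A\subset N\rtimes G$ has the weak relative Dixmier property. In particular, so does $A\subset A\rtimes G$.
\item Let $A\rtimes G\subset M$ be an inclusion with a faithful normal semifinite operator valued weight $F$. Then $\cK(x,A)$ intersects $A'\cap M$ whenever $x\in M^+$ and $F(x)<\infty$.
\end{enumerate}
\end{corA}

Item (1) contains Marrakchi's theorem and the relative bicentralizer theorem. We know of no earlier proof even for $A\subset A\rtimes\R^3$ with $A$ a $\rm II_1$ factor. The invariance of $A$ cannot be omitted, already for $G=\mathbb T^3$; see Subsection \ref{example}.

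As in \cite{Zh26}, we average with a Markov process built from elements of $A$. The new point is to make this process stay in a region of polynomial volume for a much longer time. We attach to $A$ a chain of copies of $L^2(G)$, with $G$-invariant couplings, whose far end is pinned at the identity. We then run a Gibbs sampler of Chen--Kastoryano--Gily\'en \cite{CKG23} and Ding--Li--Lin \cite{DLL24} at the near end. By a Lieb--Robinson bound \cite{LR72}, the pin affects the sampler by an arbitrarily high power of the small parameter. The exponent in the volume does not depend on the length of the chain.

\subsection*{Application 1: Galois correspondences}

An action $G\curvearrowright A$ is \emph{strictly outer} if $A'\cap(A\rtimes G)=\C$. Boutonnet and Brothier \cite{BB17} conjectured that the intermediate subfactors of such a crossed product all come from closed subgroups. This was known for discrete and for compact groups \cite{ILP98,BB17}, and for totally disconnected groups by \cite{BB17}, \cite[Theorem F]{Is25} and \cite{Ni26}.

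\begin{thmA}\label{C}
Let $G\curvearrowright A$ be a strictly outer action of a locally compact group on a $\sigma$-finite factor. Then every von Neumann algebra between $A$ and $A\rtimes G$ equals $A\rtimes H$ for a closed subgroup $H\le G$.
\end{thmA}

\subsection*{Application 2: Bicentralizers of group actions}

The \emph{bicentralizer} $\mathrm B(A,\alpha)$ of an action on a $\rm II_1$ factor consists of all $b\in A$ such that $\|[y_i,b]\|_2\to0$ for every bounded net $(y_i)$ with $\|\alpha_g(y_i)-y_i\|_2\to0$ uniformly on compact sets. Houdayer and Marrakchi conjectured the following statement (see \cite[Conjecture H]{HM26} and the discussion after it). They proved it for $\R$ and for groups with a compact open subgroup.

\begin{thmA}\label{D}
Let $\alpha\colon G\curvearrowright A$ be a strictly outer action of an amenable locally compact group on a $\rm II_1$ factor. Then $\mathrm B(A,\alpha)=\C$.
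\end{thmA}

By \cite[Theorem F and Corollary G]{HM26}, it follows that such an action has the Rokhlin property when $A$ is amenable. It also follows that any two strictly outer actions of a second countable locally compact abelian group on the hyperfinite $\rm II_1$ factor are cocycle conjugate. We do not address the uniqueness part of their conjecture for nonabelian groups.

\section{Preliminaries}

Inclusions are unital, and weights and operator valued weights are faithful, normal and semifinite. We write $|y|^2=y^*y$, and $|S|$ for the left Haar measure of a set $S$. See \cite{Ta03} for modular theory and crossed products.

\subsection{Weak Dixmier semigroups}

Let $\D(A\subset M)$ be the point $\sigma$-weak closure of the convex hull of $\{\Ad(v)\mid v\in\mathcal U(A)\}$. By \cite[Remark 3.7 and Corollary 3.8]{Ma19}, it contains an idempotent $\Phi$ such that
\begin{equation}\label{min}
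\Phi\circ\theta\circ\Phi=\Phi\qquad\text{for all }\theta\in\D(A\subset M).
\end{equation}
A map $\sum_ja_j^*(\cdot)a_j$, with finitely many $a_j\in A$ and $\sum_j|a_j|^2=1$, is called \emph{inner}. Let $\cI(A\subset M)$ be the point $\sigma$-weak closure of the inner maps. It is a compact convex semigroup containing $\D(A\subset M)$. We use three elementary facts.

First, let $\theta\in\cI(A\ovt\B(\cH)\subset M\ovt\B(\cH))$ and let $\sigma$ be a normal state on $\B(\cH)$. Then $x\mapsto(\id\otimes\sigma)\theta(x\otimes1)$ belongs to $\cI(A\subset M)$. To see this, expand the coefficients of an inner map as matrices.

Second, let $V_1,\dots,V_m,W\in A$ satisfy $W+W^*=\sum_i|V_i|^2$, and put
\begin{equation}\label{gen}
\cL(y)=\sum_iV_i^*yV_i-W^*y-yW .
\end{equation}
Then $e^{t\cL}\in\cI(A\subset M)$ for $t\ge0$. Indeed, the inner map with coefficients $\sqrt sV_ib_s$ and $(1-sW)b_s$, where $b_s=(1+s^2|W|^2)^{-1/2}$, equals $\id+s\cL+O(s^2)$. For $c=c^*$ we have
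\begin{equation}\label{cdc}
\sum_i|[V_i,c]|^2=\cL(c^2)-\cL(c)c-c\cL(c).
\end{equation}

Third, let $Y=\sum_j\varepsilon_ja_j$, where the $\varepsilon_j$ are independent and uniform in $\{\pm1,\pm i\}$. Then
\begin{equation}\label{four}
\EE\,Y^*yY=\sum_ja_j^*ya_j,\qquad
\EE|Y|^4\le\Big(\sum_j|a_j|^2\Big)^2+\sum_{j,k}a_j^*a_ka_k^*a_j .
\end{equation}

\subsection{Operator valued weights}

Put $\mathfrak n_E=\{y\mid E(y^*y)<\infty\}$. If $\tau$ is a trace on $A$, then $A$ lies in the centralizer of $\tau\circ E$. The dual operator valued weight $T\colon N\rtimes G\to N$ satisfies
\begin{equation}\label{dual}
T(|u(\xi)|^2)=\int_G|\xi(g)|^2dg\qquad(\xi\in C_c(G,N));
\end{equation}
see \cite{Ha78}. In the setting of Theorem \ref{A}, put $\alpha_g=\Ad(u_g)|_A$. Let $\cC(E,u)$ be the set of $x\in M$ with $0\le x\le1$ that satisfy \eqref{int} with $C=1$.

\begin{lem}\label{class}
\begin{enumerate}
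\item $\cC(E,u)$ is convex, $\sigma$-weakly compact and invariant under $\cI(A\subset M)$.
\item Let $w_g=(u_g\otimes1)c_g$ be a continuous representation, with $c_g\in\mathcal U(A\ovt\B(\cH))$. Then $\cC(E,u)\otimes1\subset\cC(E\otimes\id,w)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Compactness follows from the lower semicontinuity of $E$. If $(a_j)$ are the coefficients of an inner map, then $a_ju(\xi)=u(\xi_j)$ with $\xi_j(g)=\alpha_g^{-1}(a_j)\xi(g)$, and $\sum_j|\xi_j(g)|^2=|\xi(g)|^2$. This gives the invariance.

(2) Replacing $\xi(g)$ by $c_g\xi(g)$, we may assume $c_g=1$. Write $\xi=(\xi_{ij})$ as a matrix. Applying \eqref{int} to finite sums $\sum_j\xi_{ij}b_j$ with $b_j\in A$ gives
\[
\big[E(u(\xi_{ij})^*xu(\xi_{ik}))\big]_{j,k}\le\Big[\int\xi_{ij}^*\xi_{ik}\,dg\Big]_{j,k}
\]
for $j,k$ in any finite set. Now sum over $i$.
\end{proof}

\section{Weak relative Dixmier property}

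\subsection{Inner maps and unitaries}

The next proposition reduces Theorem \ref{A} to averaging by inner maps. For properly infinite $A$ and $\cC$ the self-adjoint unit ball, it is \cite[Theorem F]{Zh26}.

\begin{prop}\label{unitary}
Let $\cC$ be a $\sigma$-weakly compact convex set of self-adjoint elements of $M$ that is invariant under $\cI(A\subset M)$. Suppose that some element of $\cI(A\subset M)$ maps $\cC$ into $A'\cap M$. Then so does every idempotent $\Phi\in\D(A\subset M)$ satisfying \eqref{min}.
\end{prop}
\begin{proof}
In the Banach space of continuous affine functions on $\cC$, pointwise convergence is weak convergence. By Mazur's theorem there are therefore inner maps $\phi_\iota$ such that
\[
\sup_{x\in\cC}|\omega([a,\phi_\iota(x)])|\to0\qquad(a\in A,\ \omega\in M_*).
\]
This persists if $\phi_\iota$ is replaced by $\phi_\iota\circ\psi_\iota$ with $\psi_\iota$ inner. If $(a_j)$ and $(b_k)$ are the coefficients of $\phi_\iota$ and $\psi_\iota$, this replaces $h=\sum_ja_ja_j^*$ by $\sum_kb_khb_k^*$. We can arrange that the latter is at most $2$. On the finite part of $A$, the element $h$ has central trace $1$, and Dixmier's theorem applies. On the properly infinite part, take $b_k=m^{-1/2}s_k$ for $m\ge\|h\|$ isometries $s_k$ with orthogonal ranges. So assume $\sum_ja_ja_j^*\le2$. Take all limits along a fixed cofinal ultrafilter, and put $\Psi=\lim\phi_\iota$. Then $\Psi(\cC)\subset A'\cap M$.

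Let $b\in\Phi(\cC)\subset\cC$. For a net $Y=(Y_\iota)$ of finitely valued random elements of $A$, put
\[
\|Y\|_b=\big\|\Phi\big(\lim\EE|[Y_\iota,b]|^2\big)\big\|^{1/2}.
\]
This is a seminorm, and $\|Y\|_b\le2\|b\|\sup_\iota\|\EE|Y_\iota|^2\|^{1/2}$.

Suppose that the $Y_\iota$ are unitary, and let $\theta=\lim\EE\Ad(Y_\iota^*)$. Then
\[
\lim\EE|[Y_\iota,b]|^2=\theta(b^2)-\theta(b)b-b\theta(b)+b^2.
\]
Since $b^2\le\Phi(b^2)$, equation \eqref{min} gives $\Phi\theta(b^2)\le\Phi(b^2)$. The Choi--Effros identity $\Phi(yb)=\Phi(\Phi(y)b)$ gives $\Phi(\theta(b)b)=\Phi(b^2)$. Hence $\|Y\|_b=0$. By linearity the same holds for all uniformly bounded $Y$.

Now let $Y_\iota=\sum_j\varepsilon_ja_j$. By \eqref{four}, $\EE|Y_\iota|^4\le3$. Thus $Y_\iota'=Y_\iota1_{[0,C]}(|Y_\iota|)$ satisfies $\EE|Y_\iota-Y_\iota'|^2\le3/C^2$. Letting $C\to\infty$, we get $\|Y\|_b=0$. Since $\phi_\iota(b)-b=\EE\,Y_\iota^*[b,Y_\iota]$, the Schwarz inequality gives $\Phi(\Psi(b))=\Phi(b)=b$. But $\Phi$ fixes $\Psi(b)\in A'\cap M$, so $b\in A'\cap M$.
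\end{proof}

\subsection{Two lemmas on Hamiltonians}

The first lemma is a Lieb--Robinson bound in terms of commutators; compare \cite{HHKL18}.

\begin{lem}\label{LR}
Let $v,H_0,H_1,\dots$ be bounded self-adjoint operators. Assume that $[H_i,H_j]=0$ for $|i-j|\ge2$, that $[v,H_j]=0$ for $j\ge2$, and that $\|[H_{j-1},H_j]\|\le\varepsilon$ for $j\ge3$. Put $\sigma^j_t=\Ad e^{it(H_0+\dots+H_j)}$. Then for $j\ge1$,
\[
\|\sigma^j_t(v)-\sigma^{j-1}_t(v)\|\le2\|v\|\,(2\varepsilon t^2)^{\lfloor(j-1)/2\rfloor}.
\]
\end{lem}
\begin{proof}
Let $\delta_j$ be the supremum of the left side over $|t|\le T$. We may assume $j\ge3$ and $2\varepsilon T^2\le1$. By Duhamel's formula, the left side is at most $|\int_0^t\|[H_j,\sigma_s^{j-1}(v)]\|\,ds|$. Put $B=[H_{j-1},H_j]$. We have $[H_j,v]=0$ and $\frac d{ds}\sigma^{j-1}_{-s}(H_j)=-i\sigma_{-s}^{j-1}(B)$. Therefore
\[
\|[H_j,\sigma_s^{j-1}(v)]\|=\|[\sigma^{j-1}_{-s}(H_j),v]\|\le\Big|\int_0^s\|[B,\sigma^{j-1}_{s'}(v)]\|\,ds'\Big|.
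\]
As $B$ commutes with $\sigma^{j-3}_{s'}(v)$, the integrand is at most $2\varepsilon(\delta_{j-1}+\delta_{j-2})$. So $\delta_j\le\varepsilon T^2(\delta_{j-1}+\delta_{j-2})$, and we conclude by induction.
\end{proof}

For $\varphi\in C_c^\infty(\R)$ write $\varphi(s)=\int\hat\varphi(t)e^{its}dt$. If $e^{it\delta}$ is a group of isometries, put $\varphi(\delta)=\int\hat\varphi(t)e^{it\delta}dt$. Fix an even real $\gamma\in C_c^\infty((-1,1))$ with $\gamma(0)=1$. Fix also a real $\kappa\in C_c^\infty(\R)$ with $\kappa(s)=(1+e^{s/2})^{-1}$ for $|s|\le3$. Given bounded self-adjoint operators $H,v_1,\dots,v_m$, let $\delta=[H,\cdot\,]$ and
\begin{equation}\label{VW}
V_i=e^{-\delta/4}\gamma(\delta)v_i,\qquad W=\kappa(\delta)\Big(\sum_i|V_i|^2\Big).
\end{equation}
The norms of $V_i$ and $W$ are bounded independently of $H$. Their Arveson spectra for $\delta$ lie in $[-1,1]$ and $[-2,2]$, respectively. The following computation is from \cite{DLL24}.

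\begin{lem}\label{KMS}
We have $W+W^*=\sum_i|V_i|^2$ and $\sum_iV_ie^{-H}V_i^*=We^{-H}+e^{-H}W^*$.
\end{lem}
\begin{proof}
Put $S=\sum_i|V_i|^2$ and $\varrho=e^{-H}$. Then $W^*=\kappa(-\delta)S$. On $[-3,3]$ we have $\kappa(s)+\kappa(-s)=1$ and $e^{s/2}\kappa(s)=\kappa(-s)$. Hence $W+W^*=S$ and $W\varrho=\varrho^{1/2}W^*\varrho^{1/2}$. It follows that $W\varrho+\varrho W^*=\varrho^{1/2}S\varrho^{1/2}$. Finally, $V_i=\varrho^{1/4}v_i'\varrho^{-1/4}$ with $v_i'=\gamma(\delta)v_i$ self-adjoint. So $V_i\varrho V_i^*=\varrho^{1/2}|V_i|^2\varrho^{1/2}$.
\end{proof}

\subsection{Tracial subalgebras}\label{tracial}

In this subsection we keep the setting of Theorem \ref{A} and put $\cC=\cC(E,u)$. We assume that $A$ has a trace $\tau$ which $\alpha$ scales by a continuous character of $G$.

Let $K\le G$ be a compact normal subgroup such that $\bar G=G/K$ is a Lie group, of dimension $d$. Let $p_K=\int_Ku_k\,dk$, with respect to the Haar probability measure. Fix a left invariant Riemannian metric on $\bar G$ and put $\ell(t)=\min(1,\operatorname{dist}(e,t))$. Then $\ell$ is symmetric and subadditive, and $\{\ell<1\}$ is relatively compact. We also regard $\ell$ as a function on $G$. Call $a\in A$ \emph{Lipschitz} if $\|\alpha_g(a)-a\|\le C\ell(g)$ for some $C$ and all $g\in G$.

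\begin{prop}\label{key}
Let $h\in A$ be Lipschitz, with $0\le h\le1$ and $\tau(1_{[0,1)}(h))<\infty$, and put $q=1_{\{0\}}(h)$. Let $a_1,\dots,a_m\in A$ be self-adjoint and Lipschitz, with $ha_i=0$. Then there is $\Psi\in\cI(A\subset M)$ such that
\[
[a_i,\Psi(x)]\,p_Kq=0\qquad(x\in\cC,\ 1\le i\le m).
\]
\end{prop}
\begin{proof}
Put $n=2d(d+2)+2$. Let $R$ be a large integer and $r=R^{-16}$. Constants $C$ may depend on the data and on $n$, but not on $R$ or $x$.

\medskip\noindent\textbf{Step 1: the chain.}
Let $\cH=L^2(\bar G^n)$, with variables $t_1,\dots,t_n$, and set $t_{n+1}=e$. Put
\[
\cA=A\ovt\B(\cH),\qquad\cM=M\ovt\B(\cH),\qquad\tilde E=E\otimes\id,\qquad w_g=u_g\otimes\lambda_g^{\otimes n}.
\]
Here $\lambda$ and $\rho$ are the left and right regular representations of $\bar G$. Denote the product trace on $\cA$ by $\Tr$. For Lipschitz $a$, let $\pi(a)\in\cA$ be the function $t\mapsto\alpha_{t_1}(a)$.

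Let $\mu$ be the image under $\exp$ of a fixed smooth even probability density on the unit ball of the Lie algebra, rescaled by $r$. Then $\mu$ is symmetric and supported in $\{\ell\le r\}$. Write $\rho_j(\mu)$ for the self-adjoint contraction $\rho(\mu)$ acting on the variable $t_j$. Define positive operators
\[
H_0=4R\,\pi(h),\qquad H_{2j-1}=R^4(1-\rho_j(\mu)),\qquad H_{2j}=R^4\ell(t_j^{-1}t_{j+1})\qquad(1\le j\le n).
\]
Put $\Hc=H_1+\dots+H_{2n}\in\B(\cH)$ and $H=H_0+\Hc$. The following properties are immediate.
\begin{itemize}
\item The operators $\pi(a_i)$ and $H_0,\dots,H_{2n-1}$ commute with every $w_g$.
\item The hypotheses of Lemma \ref{LR} hold for $v=\pi(a_i)$, with $\varepsilon=R^8r=r^{1/2}$.
\item $[H_0,\pi(a_i)]=0$ and $\|[H_1,\pi(a_i)]\|\le CR^4r$.
\item $\ell(t_j)\le R^{-4}\Hc$ for all $j$, by subadditivity.
\end{itemize}

\medskip\noindent\textbf{Step 2: vectors of low energy.}
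Let $Q=(1-\ell)\rho(\mu)$, a contraction on $L^2(\bar G)$. Its kernel is supported in a fixed compact set, is bounded by $Cr^{-d}$, and has Lipschitz constant at most $Cr^{-d-1}$. Thus
\[
\|Q\|_{\rm HS}\le Cr^{-d},\qquad\|(\lambda_g-1)Q\|\le Cr^{-d-1}\ell(g).
\]
Let $\zeta$ be a unit vector in the range of $1_{[0,2R]}(\Hc)$. Then $\|\ell(t_j)\zeta\|^2\le2R^{-3}$ and $\|(1-\rho_j(\mu))\zeta\|^2\le4R^{-3}$. So $Q$, acting on any one variable, moves $\zeta$ by at most $4R^{-3/2}$. It follows that
\begin{equation}\label{left}
\|\lambda_g^{\otimes n}\zeta-\zeta\|\le C\big(R^{-3/2}+r^{-d-1}\ell(g)\big).
\end{equation}
It also follows that $\|Q^{\otimes n}\zeta\|\ge1/2$. Writing $\nu(s)$ for the rank of $1_{[0,s]}(\Hc)$, we obtain
\begin{equation}\label{count}
\nu(2R)\le4\|Q\|_{\rm HS}^{2n}\le Cr^{-2dn}.
\end{equation}

Let $\zeta_0\in L^2(\bar G)$ be a smooth bump function of norm one, rescaled to $\{\ell\le R^{-4}\}$. Then $\|\rho_s\zeta_0-\zeta_0\|\le CR^4r$ for $\ell(s)\le r$. So $\langle\Hc\zeta_0^{\otimes n},\zeta_0^{\otimes n}\rangle\le C$. Put
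\[
P=1_{[0,R]}(\Hc),\qquad Z=\Tr(e^{-\Hc}P),\qquad\sigma=Z^{-1}e^{-\Hc}P .
\]
Then $Z\ge1/C$. We regard the density matrix $\sigma$ as a state on $\B(\cH)$. It satisfies $\sigma(\ell(t_1))\le R^{-3}$.

\medskip\noindent\textbf{Step 3: a Gibbs density.}
Put $D=Z^{-1}e^{-H}1_{[0,R+1]}(H)$ and $X=q\otimes\sigma^{1/2}$. We claim that $\Tr(D)\le C$, and that there is $y\in\cA$ with
\begin{equation}\label{dom}
\|y\|\le C,\qquad\|D^{1/2}y-X\|_2\le CR^{-1/2}.
\end{equation}
Let $H^\circ=4R\,h\otimes1+\Hc$. The operator $H-H^\circ$ is an $A$-valued function of $t_1$, of norm at most $CR\,\ell(t_1)$. Therefore
\[
H\ge(1-CR^{-3})H^\circ,\qquad(H-H^\circ)^2\le CR^{-2}\Hc .
\]
For $s\le R+3$, the first inequality gives $1_{[0,s]}(H)\wedge1_{(s+1,\infty)}(H^\circ)=0$. Also $1_{[0,s+1]}(H^\circ)\le1_{[0,1)}(h)\otimes1_{[0,s+1]}(\Hc)$. Hence
\begin{equation}\label{count2}
\Tr1_{[0,s]}(H)\le C\nu(s+1)\qquad(s\le R+3).
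\end{equation}
Together with \eqref{count}, this yields
\[
Z\Tr(D)\le C\sum_{j=0}^{R+1}e^{-j}\nu(j+2)\le C\big(Z+e^{-R}\nu(R+3)\big)\le CZ .
\]

Next let $\partial(z)=Hz-zH^\circ$. The group $e^{it\partial}$ is isometric on $\cA$ and on $L^2(\cA)$. Put $X'=\gamma(\partial)X$. Since $X$ commutes with $H^\circ$,
\[
\|X'-X\|_2\le C\|\partial X\|_2=C\|(H-H^\circ)X\|_2\le CR^{-1/2}.
\]
We have $X=X1_{[0,R]}(H^\circ)$, so $X'=1_{[0,R+1]}(H)X'$. Moreover $X=Z^{-1/2}(q\otimes P)e^{-H^\circ/2}$. Thus $X'=D^{1/2}y$, where $y=e^{\partial/2}\gamma(\partial)(q\otimes P)$. As $e^{s/2}\gamma(s)$ is a fixed test function, $\|y\|\le C$. This proves the claim.

\medskip\noindent\textbf{Step 4: an invariant generator.}
Define $V_i,W\in\cA$ by \eqref{VW}, with $v_i=\pi(a_i)$ and the Hamiltonian $H-H_{2n}$. Let $\cL$ be the generator \eqref{gen} on $\cM$. By Step 1, the operators $V_i$ and $W$ commute with every $w_g$, and
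\begin{equation}\label{close}
\|V_i-\pi(a_i)\|\le C\|[H_1,\pi(a_i)]\|\le CR^4r .
\end{equation}
Put $\cL_*(z)=\sum_iV_izV_i^*-Wz-zW^*$. We claim that
\begin{equation}\label{stat}
\|\cL_*(D)\|_1\le Cr^{(n-1)/2}=Cr^{d(d+2)+1/2}.
\end{equation}
Let $V_i'$, $W'$ and $\cL_*'$ be defined in the same way from the full Hamiltonian $H$. These operators are integrals of time evolutions of the $\pi(a_i)$, or of products of two of them, against fixed Schwartz functions. Lemma \ref{LR} with $j=2n$ therefore gives $\|V_i-V_i'\|+\|W-W'\|\le Cr^{(n-1)/2}$. Since $\Tr(D)\le C$, it remains to bound $\cL'_*(D)$.

By Lemma \ref{KMS}, $\cL_*'(e^{-H})=0$. Hence $\cL_*'(D)=-Z^{-1}\cL_*'(e^{-H}1_{(R+1,\infty)}(H))$ has operator norm at most $Ce^{-R}$. By the spectral bounds on $V_i'$ and $W'$, its supports lie under $1_{[0,R+3]}(H)$. So \eqref{count} and \eqref{count2} give $\|\cL_*'(D)\|_1\le Ce^{-R}r^{-2dn}$. This proves \eqref{stat}.

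\medskip\noindent\textbf{Step 5: averaging.}
Choose a continuous $K$-invariant probability density $\eta$ on $G$, supported in $\{\ell\le r^{d+2}\}$, with $\|\eta\|_2^2\le Cr^{-d(d+2)}$. Put $f=w(\eta)$ and $T=r^{-d(d+2)-1}$. For $x\in\cC$ define
\[
c=\frac1T\int_0^Te^{t\cL}(x\otimes1)\,dt,\qquad\phi_R(x)=(\id\otimes\sigma)(c).
\]
The same formula for all $x\in M$ defines a map $\phi_R\in\cI(A\subset M)$.

By Lemma \ref{class}, $c\in\cC(\tilde E,w)$, and $T\cL(c)$ is a difference of two elements of $\cC(\tilde E,w)$. For $c',c''\in\cC(\tilde E,w)$ we have $c'^2\le c'$. So $c'f\in\mathfrak n_{\tilde E}$, and $\|\tilde E(f^*c'c''f)\|\le\|\eta\|_2^2$ by the Schwarz inequality. Since $f$ commutes with the coefficients of $\cL$, we have $\tilde E(f^*\cL(c^2)f)=\cL(\tilde E(f^*c^2f))$. Put $\psi=\Tr\circ\tilde E$. Then \eqref{cdc} and \eqref{stat} give
\begin{equation}\label{energy}
\sum_i\|[V_i,c]fD^{1/2}\|_\psi^2\le\|\eta\|_2^2\Big(\|\cL_*(D)\|_1+\frac{4\Tr(D)}T\Big)\le Cr^{1/2}.
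\end{equation}

We now pass to fixed vectors. Identify $L^2(\cM,\psi)$ with $L^2(M,\tau\circ E)\otimes\mathrm{HS}(\cH)$. Write $\Lambda$ and $J$ for the GNS maps and the modular conjugations. Fix $b\in\mathfrak n_E$. The formula $I(z)=J\Lambda((b\otimes1)z^*)$ defines a linear map $L^2(\cA)\to L^2(\cM)$ of norm at most $\|E(b^*b)\|^{1/2}$.

Suppose that $z\in\cA$ has right support $p$ of finite trace. As $z$ is in the centralizer, $I(z)=zJ\Lambda((b\otimes1)p)$. The identity $z_1J\Lambda(z_2)=Jz_2J\Lambda(z_1)$ then gives
\[
\|z'I(z)\|\le\|b\|\,\|z'z\|_\psi\qquad(z'\in\cM).
\]
Take $z=D^{1/2}y$ and $z'=[V_i,c]f$. Note that $I(X)=\xi\otimes\sigma^{1/2}$, where $\xi=J\Lambda(bq)$. From \eqref{dom} and \eqref{energy} we get $\|[V_i,c]f(\xi\otimes\sigma^{1/2})\|\to0$ as $R\to\infty$. By \eqref{left}, and because $u(\eta)\to p_K$ strongly, $\|f(\xi\otimes\sigma^{1/2})-p_K\xi\otimes\sigma^{1/2}\|\to0$. Hence
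\[
\|[V_i,c](p_K\xi\otimes\sigma^{1/2})\|\to0 .
\]
By \eqref{close} and $\sigma(\ell(t_1))\to0$, both $V_i-a_i\otimes1$ and its adjoint tend to $0$ on $\xi'\otimes\sigma^{1/2}$, for each $\xi'\in L^2(M)$. Therefore
\[
\langle[a_i,\phi_R(x)]p_K\xi,\xi'\rangle=\langle[a_i\otimes1,c](p_K\xi\otimes\sigma^{1/2}),\,\xi'\otimes\sigma^{1/2}\rangle\to0 .
\]
The vectors $\xi=J\Lambda(bq)$, $b\in\mathfrak n_E$, are dense in $qL^2(M)$. So any cluster point $\Psi$ of $(\phi_R)$ has the required property.
\end{proof}

\begin{prop}\label{semifinite}
If $\alpha$ scales a trace on $A$ by a continuous character, then some $\Psi\in\cI(A\subset M)$ maps $\cC(E,u)$ into $A'\cap M$.
\end{prop}
\begin{proof}
Passing to an open subgroup only enlarges $\cC(E,u)$. By the Gleason--Yamabe theorem \cite{MZ55}, we may thus assume that each open neighborhood $O$ of $e$ contains a compact normal subgroup $K$ with $G/K$ a Lie group. Choose a probability density $\theta$ supported in $O$ and lifted from a test function on $G/K$. For every $b\in A$, the element $\alpha_\theta(b)=\int\theta(g)\alpha_g(b)\,dg$ is Lipschitz.

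Fix smooth functions $\kappa_0,\kappa_1\colon[0,1]\to[0,1]$ such that $\kappa_0=1$ on $[0,\frac14]$, $\kappa_0=0$ on $[\frac12,1]$, $\kappa_1=0$ on $[0,\frac12]$ and $\kappa_1(1)=1$. Let $p\in A$ be a projection of finite trace, and let $b_1,\dots,b_m\in A$ be self-adjoint. Put
\[
p'=\alpha_\theta(p),\qquad h=\kappa_0(p'),\qquad a_i=\kappa_1(p')\alpha_\theta(b_i)\kappa_1(p').
\]
Smooth functional calculus preserves Lipschitz elements, and $\tau(p')<\infty$. So Proposition \ref{key} applies. Since $q\kappa_1(p')=\kappa_1(p')$, it gives $\Psi_O$ with $[a_i,\Psi_O(x)]p_K\kappa_1(p')=0$ for $x\in\cC(E,u)$.

As $O$ shrinks, we have $p_K\to1$, $\kappa_1(p')\to p$ and $a_i\to pb_ip$ strongly. A cluster point $\Psi$ of $(\Psi_O)$ therefore satisfies $[pb_ip,\Psi(x)]p=0$. Finally, let $p$ increase to $1$, let the finite set $\{b_i\}$ exhaust the self-adjoint part of $A$, and take another cluster point.
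\end{proof}

\subsection{Proof of Theorem \ref{A}}

Fix a weight $\varphi$ on $A$. Let $B\subset\tilde A:=A\ovt\B(L^2(\R))$ be the continuous core, in its regular representation. The characters $v_s\in1\otimes L^\infty(\R)$ implement the dual action, and $\tilde A=B\rtimes\R$. Let $T\colon\tilde A\to B$ be the dual operator valued weight. Put $\tilde M=M\ovt\B(L^2(\R))$ and
\[
w_g=c_g(u_g\otimes1),\qquad c_g(t)=[D\varphi:D\varphi\circ\alpha_g^{-1}]_{-t}.
\]
Then $w$ is a continuous representation that commutes with $v$. It implements the canonical trace preserving extension of $\alpha$ to $B$. So $\tilde u_{(g,s)}=w_gv_s$ is a representation of $G\times\R$ that normalizes $B$ and scales its trace by a character.

For $\xi\in C_c(G\times\R,B)$ we have $\tilde u(\xi)=w(\xi')$, where $\xi'(g)=\int v_s\xi(g,s)\,ds$. Lemma \ref{class}(2) and \eqref{dual} show that
\[
\cC(E,u)\otimes1\subset\cC\big(T\circ(E\otimes\id),\tilde u\big).
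\]
By Proposition \ref{semifinite}, some $\Psi_1\in\cI(B\subset\tilde M)$ maps this set into $B'\cap\tilde M$. Let $\Psi_2$ be a cluster point of $\frac1L\int_0^L\Ad(v_s)\,ds$ as $L\to\infty$. It maps $B'\cap\tilde M$ into $\tilde A'\cap\tilde M=(A'\cap M)\otimes1$. Slicing $\Psi_2\Psi_1(x\otimes1)$ by a normal state gives an element of $\cI(A\subset M)$ that maps $\cC(E,u)$ into $A'\cap M$. Lemma \ref{class}(1) and Proposition \ref{unitary} finish the proof.\qed

\begin{proof}[\bf Proof of Corollary \ref{B}]
Let $T$ be the dual operator valued weight. In (1), take $E=E_A\circ T$, where $E_A$ is the expectation. In (2), take $E=T\circ F$. By \eqref{dual}, condition \eqref{int} holds with $C=\|x\|$ and $C=\|F(x)\|$, respectively. In (1), the map given by Theorem \ref{A} is linear, so it sends all of $N\rtimes G$ into the relative commutant.
\end{proof}

\subsection{An example}\label{example}

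Let $Y_0=\{\pm1\}^{\Z^3}\times\Z^3$, with the product of the uniform measure and the counting measure. Let $S$ consist of seven transformations of $(y,z)\in Y_0$: the six unit steps of $z$, and the sign change of $y(z)$. Let $\Gamma$ be the free group on $a,b$, and let $\Omega=S^\Gamma$ be the Bernoulli shift. Define an action on $Y=\Omega\times Y_0$ by
\[
a(\omega,y_0)=(a\omega,y_0),\qquad b(\omega,y_0)=(b\omega,\omega_e(y_0)).
\]
It commutes with the simultaneous translations of $y$ and $z$. Hence $M=L^\infty(Y)\rtimes\Gamma$ is a crossed product $N\rtimes\mathbb T^3$, where $N=L^\infty(Y/\Z^3)\rtimes\Gamma$ is finite. The subalgebra $A=L\Gamma\subset N$ is with expectation, but it is not invariant.

The action on $Y$ is ergodic. Indeed, an $a$-invariant function does not depend on $\omega$. If it is also $b$-invariant, it is $S$-invariant and hence constant.

Let $x=y(0)\in L^\infty(Y)$. A reduced word reads distinct coordinates of $\omega$, so it moves $(y,z)$ by a random walk with steps uniform in $S$. By transience, there is $z_0$ from which this walk reaches $z=0$ with probability at most $1/4$. The normal functional $\chi(F)=\int F(\omega,y,z_0)\,y(0)\,d\omega\,dy$ then satisfies $\chi(1)=0$ and $\chi(g\cdot x)\ge1/2$ for all $g\in\Gamma$. The expectation onto $L^\infty(Y)$ maps $\cK(x,A)$ into the closed convex hull of $\Gamma\cdot x$, and it maps $A'\cap M$ into the constants. Thus $\cK(x,A)\cap A'=\emptyset$.

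\section{Galois correspondences}

In this section and the next, $\alpha\colon G\curvearrowright A$ is a strictly outer action on a $\sigma$-finite factor. We represent $M=A\rtimes G$ on $L^2(A)\otimes L^2(G)$ by $a\mapsto a\otimes1$ and $u_g=U_g\otimes\lambda_g$, where $U$ is the canonical implementation. We use Haagerup's $L^p$-spaces, with the functional $\tr$ on $L^1$.

\subsection{Square roots of Gram matrices}

Put $\tilde A=A\ovt\B(L^2(G))$, and let $\pi(a)\in\tilde A$ be the function $t\mapsto\alpha_t(a)$.

\begin{lem}\label{forget}
There is a net of inner maps, with coefficients $a_j=a_j^\iota\in A$, such that $\|\sum_j\pi(a_j)\,\omega\,\pi(a_j)^*\|_1\to0$ for every $\omega\in L^1(\tilde A)$ that vanishes on $1\otimes L^\infty(G)$.
\end{lem}
\begin{proof}
By Corollary \ref{B}, a net of inner maps $\phi_\iota$ converges on $M$ to a scalar valued map. Then $\phi_\iota\otimes\id$ converges on $M\ovt\B(L^2(G))$ to a map with values in $1\otimes\B(L^2(G))$. Let $\mathsf u\in M\ovt L^\infty(G)$ be the function $t\mapsto u_t$, so that $\pi(a)=\mathsf u(a\otimes1)\mathsf u^*$. The maps $\sum_j\pi(a_j)^*(\cdot)\pi(a_j)$ thus converge on $\tilde A$, and every value of the limit has the form $\mathsf u(1\otimes k)\mathsf u^*\in\tilde A$.

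On $L^2(A)\otimes L^2(G)\otimes L^2(G)$, the algebra $\tilde A$ commutes with the functions $f(s)$ of the middle variable. Hence $1\otimes k$ commutes with $(s,t)\mapsto f(ts)$ for all $f\in C_c(G)$. This forces $k\in L^\infty(G)$, so the limit takes values in $1\otimes L^\infty(G)$. The convergence in the statement therefore holds weakly. Mazur's theorem gives convex combinations for which it holds in norm.
\end{proof}

Fix such a net. For a unit vector $\xi\in L^2(A)^+$ and a relatively compact Borel set $S\subset G$, consider the row $\Xi(\xi,S)=(\pi(a_j)(\xi\otimes1_S))_j$. It is an element of a corner of $L^2(A\ovt\B(L^2(G)\oplus\C^n))$, where $n$ is the number of coefficients. Put
\[
X(\xi,S)=|\Xi(\xi,S)|=\Big[\xi\int_S\alpha_t(a_i^*a_j)\,dt\ \xi\Big]_{i,j}^{1/2}\in\mathbb M_n(L^2(A)).
\]
This square root is the one that appears in Petz's recovery map. We suppress the index $\iota$.

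\begin{lem}\label{gram}
Let $X=X(\xi,S)$ and $X'=X(\xi',S')$.
\begin{enumerate}
\item $\sum_{i,j}X_{ij}^*X_{ij}=\sum_{i,j}X_{ij}X_{ij}^*=|S|\,\xi^2$.
\item Applying $U_g$ to the entries of $X$ gives $X(U_g\xi,gS)$.
\item $\|X-X'\|_2^2\le(|S|^{1/2}+|S'|^{1/2})\,\|\xi\otimes1_S-\xi'\otimes1_{S'}\|$.
\item For $a,b\in A$ acting diagonally, $\lim_\iota\tr(XaX'b)=|S\cap S'|\,\tr(\xi a\xi')\,\tr(\xi'b\xi)$.
\end{enumerate}
\end{lem}
\begin{proof}
Items (1) and (2) follow from the formula for $X^2$. Write $\Xi=\Xi(\xi,S)$ and $\Xi'=\Xi(\xi',S')$. The row $\Xi$ depends isometrically on $\xi\otimes1_S$. So (3) follows from the Powers--St{\o}rmer inequality $\|X-X'\|_2^2\le\|\Xi^*\Xi-\Xi'^*\Xi'\|_1$.

For (4), take polar decompositions $\Xi=vX=\varrho^{1/2}v$ and $\Xi'=v'X'=\varrho'^{1/2}v'$. For a Borel set $S_0$, put $\varrho_{S_0}=\Xi(\xi,S_0)\Xi(\xi,S_0)^*$. Let $\approx$ mean that the difference tends to $0$ in norm. Lemma \ref{forget} gives
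\[
\Xi a\Xi'^*\approx\tr(\xi a\xi')\varrho_{S\cap S'},\qquad\varrho\approx\varrho_{S\cap S'}+\varrho_{S\setminus S'},\qquad\varrho'\approx\varrho_{S\cap S'}+\varrho_{S'\setminus S}.
\]
The support of $\varrho_{S_0}$ lies under $1\otimes1_{S_0}$, so the summands are orthogonal. By the Powers--St{\o}rmer inequality, $\varrho^{1/2}\varrho'^{1/2}\approx\varrho_{S\cap S'}$. Since $X=v^*\Xi$ and $X'=\Xi'^*v'$, we obtain
\[
\tr(XaX'b)=\tr(\Xi a\Xi'^*\,v'bv^*)\approx\tr(\xi a\xi')\tr(\varrho^{1/2}\varrho'^{1/2}v'bv^*)=\tr(\xi a\xi')\tr(\Xi'b\Xi^*).
\]
The last trace equals $|S\cap S'|\tr(\xi'b\xi)$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

Fix a faithful normal state $\varphi=\xi^2$ on $A$, with dual weight $\hat\varphi$. Let $\Pi=\omega_\xi\otimes\id\colon M\to LG$, and identify $LG$ with $u(G)''\subset M$. For $\psi$ in the Fourier algebra $A(G)$, let $m_\psi$ be the multiplier $au_g\mapsto\psi(g)au_g$.

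By Lemma \ref{gram}(1), $X(\xi,S)_{ij}=y^S_{ij}\xi$ for some $y_{ij}^S\in A$ with
\[
\sum_{i,j}|y^S_{ij}|^2=|S|,\qquad\sum_{i,j}\varphi(y_{ij}^{S*}(\cdot)y^S_{ij})=|S|\varphi .
\]
Put $\Theta_\iota(x)=\sum_{i,j}y_{ij}^{S*}xy_{ij}^{S'}$ and $\psi(g)=|S\cap gS'|$. We claim that
\begin{equation}\label{limit}
\Theta_\iota(x)\to m_\psi(\Pi(x))\quad\text{$\sigma$-weakly, for all }x\in M.
\end{equation}
The maps $\Theta_\iota$ are uniformly bounded, and the vectors $\xi\otimes f$ with $f\in C_c(G)$ are separating for $M$. So it suffices to test on these vectors. By Lemma \ref{gram}(2) and (4), for $a,b\in A$ and $f'\in L^2(G)$,
\begin{align*}
\langle\Theta_\iota(au_g)(\xi\otimes f),\xi b\otimes f'\rangle
&=\tr\big(X(\xi,S)\,a\,X(U_g\xi,gS')\,b^*\big)\langle\lambda_gf,f'\rangle\\
&\to\psi(g)\langle aU_g\xi,\xi\rangle\,\langle u_g(\xi\otimes f),\xi b\otimes f'\rangle .
\end{align*}
This proves \eqref{limit} on the linear span of the elements $au_g$.

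To extend it, put $\zeta_\iota=X(\xi,S')\otimes f$. Then $\|\Theta_\iota(z)(\xi\otimes f)\|\le|S|^{1/2}\|z\zeta_\iota\|$ for $z\in M$. For $z\in\mathfrak n_{\hat\varphi}$, the vector $z(\xi\otimes f)$ is the right convolution of $\Lambda_{\hat\varphi}(z)$ by $f$. So $\|z(\xi\otimes f)\|\le C\|z\|_{\hat\varphi}$. The second identity for $y^{S'}_{ij}$ then gives $\|z\zeta_\iota\|\le C\|z\|_{\hat\varphi}$, with $C$ independent of $\iota$. Hence, for every probability density $\eta\in C_c(G)$ and every $z\in M$,
\[
\|z\zeta_\iota\|\le\|z\|\,\|\zeta_\iota-u(\eta)\zeta_\iota\|+C\|z\Lambda_{\hat\varphi}(u(\eta))\|.
\]
By Lemma \ref{gram}(2) and (3), $\|\zeta_\iota-u(\eta)\zeta_\iota\|$ is small, uniformly in $\iota$, when $\eta$ is concentrated near $e$. Thus $\sup_\iota\|z\zeta_\iota\|\to0$ as $z\to0$ strongly in the unit ball. Since $m_\psi\circ\Pi$ is normal, Kaplansky's density theorem proves \eqref{limit}.

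Now let $A\subset N\subset M$ be an intermediate von Neumann algebra, and let $H=\{g\mid u_g\in N\}$. This is a closed subgroup, and $A\rtimes H\subset N$. Let $x\in N$. The functions $|S\cap gS'|$ span a dense subspace of $A(G)$. So \eqref{limit} shows that $m_\psi(\Pi(x))\in N$ for all $\psi\in A(G)$. If $g$ is in the support of $\Pi(x)$, then $u_g$ is a $\sigma$-weak limit of such elements \cite[Chapter 4]{Ey64}. Hence $\Pi(x)$ is supported in $H$.

Let $\psi\in A(G)$ have support disjoint from $H$. Applying the above to $a^*xb$, we get $\Pi(a^*m_\psi(x)b)=m_\psi(\Pi(a^*xb))=0$ for all $a,b\in A$. Since $A\xi$ is dense in $L^2(A)$, we have $m_\psi(x)=0$. Thus $x$ is supported in $H$, and such an element lies in $A\rtimes H$ by \cite[Theorem 3.7]{BB17}.\qed

\section{Bicentralizers of amenable group actions}

The passage from a finite family to a single bounded element below is in the spirit of \cite[Theorem 2.1]{Ma23}.

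\begin{proof}[\bf Proof of Theorem \ref{D}]
Let $\tau$ be the trace, and let $b\in\mathrm B(A,\alpha)$ with $\|b\|\le1$. Take a F{\o}lner net of compact sets $S$, so that $|gS\triangle S|/|S|\to0$ uniformly on compact sets. Put $x_{ij}=|S|^{-1/2}X(1,S)_{ij}$. By Lemma \ref{gram}, these are elements of $A$ with $\sum x_{ij}^*x_{ij}=\sum x_{ij}x_{ij}^*=1$. Choosing $\iota$ large enough for each $S$, the same lemma gives
\[
\sum_{i,j}\|\alpha_g(x_{ij})-x_{ij}\|_2^2\to0\ \text{ uniformly on compact sets},\qquad\sum_{i,j}\|[x_{ij},b]\|_2^2\to2\|b-\tau(b)\|_2^2 .
\]
Let $Y=\sum\varepsilon_{ij}x_{ij}$. By \eqref{four}, $\EE\|Y\|_4^4\le2$. Fix $C>0$, and let $Y'$ be obtained by truncating the real and imaginary parts of $Y$ to $[-C,C]$. Then $\|Y'\|\le2C$ and $\EE\|Y-Y'\|_2^2\le4/C^2$. A $1$-Lipschitz functional calculus is contractive for $\|\cdot\|_2$. So $F(g)=\|\alpha_g(Y')-Y'\|_2$ satisfies $\EE F(g)^2\to0$ uniformly on compact sets.

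We have $F(g)\le F(gh)+F(h)$. For a compact set $K$ and a compact neighborhood $O$ of $e$, this gives
\[
\sup_{g\in K}F(g)\le\frac2{|O|}\int_{KO\cup O}F(h)\,dh .
\]
Hence $\sup_KF\to0$ in probability. By the definition of the bicentralizer, $\|[Y',b]\|_2\to0$ in probability, and therefore in mean square. We conclude that
\[
2\|b-\tau(b)\|_2^2=\lim\EE\|[Y,b]\|_2^2\le16/C^2 .
\]
As $C$ is arbitrary, $b$ is a scalar.
\end{proof}

\end{document}
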